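# Rotating exceptional collections and the Kuznetsov–Smirnov conjecture for classical Hermitian symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov and Smirnov conjectured that the quantum spectrum of a Fano variety dictates a Lefschetz decomposition of its derived category, including the structure of the residual category. We prove this refinement of Dubrovin's conjecture for all Grassmannians, all Lagrangian Grassmannians, all spinor varieties, and all products of these varieties and quadrics.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a Fano variety of index $m$, with $\omega_X=\mathcal O(-m)$. Let $QS(X)$ be the spectrum of its small quantum cohomology ring with all quantum parameters set to $1$. The grading gives an action of $\mu_m$ on $QS(X)$, and we write $\rho$ for the action of $e^{2\pi i/m}$. The class $-K_X$ gives an equivariant function $\kappa\colon QS(X)\to\mathbb C$.

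**Theorem A.** *Let $X$ be a finite product of Grassmannians, Lagrangian Grassmannians, spinor varieties and smooth quadrics. There are an exceptional collection $\mathcal A$ of length $\#\{\kappa\ne0\}/m$ and exceptional objects $R_\sigma$, for $\sigma\in\kappa^{-1}(0)$, with the following properties.*

1. *$D^b(X)=\langle\mathcal R,\mathcal A,\mathcal A(1),\dots,\mathcal A(m-1)\rangle$, where $\mathcal R$ is generated by the $R_\sigma$.*
2. *$\operatorname{Ext}^\bullet(R_\sigma,R_\tau)=0$ for all $\sigma\neq\tau$.*
3. *The induced polarization $F\mapsto\mathbb L_{\mathcal A}(F(1))$ of $\mathcal R$ sends $R_\sigma$ to a shift of $R_{\rho\sigma}$.*
4. *Up to shifts, $\operatorname{Aut}(X)$ permutes the objects of $\mathcal A$ and permutes the $R_\sigma$.*

For these varieties $QS(X)$ is reduced, so Theorem A is the full statement of the Kuznetsov–Smirnov conjecture [KS2, Conjecture 1.3]. See also [K2, Conjecture 3.5].

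### Previous results

The first form of the conjecture [KS1, Conjecture 1.12] asks only for a full Lefschetz collection whose residual category is generated by completely orthogonal exceptional objects. To my knowledge, the results for Hermitian symmetric spaces were as follows.

- The conjecture holds for projective spaces, for quadrics [Ka], and for some powers of projective spaces [Mi].
- The first form holds for $Gr(k,m)$ if $\gcd(k,m)=1$ [F1], if $k=2$ [CMPS], or if $k=3$ [KS1]. For other primes $k$ it was proved in [KS1] assuming that Fonarev's collection is full.
- For Lagrangian Grassmannians and spinor varieties, collections of the predicted shape were known only in small rank. See [PS] for $LG(4,8)$ and $LG(5,10)$, and [BFS] for the proof of the conjecture for $OG_+(6,12)$.
- The Cayley plane is treated in [BKS].

Full exceptional collections without the predicted structure are known much more generally [Ka, KP, F2, SvdK].

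Theorem A removes all restrictions on the three infinite families and covers arbitrary products. As a special case, $OG_+(2^a+1,2^{a+1}+2)$ and $LG(2^a-1,2^{a+1}-2)$ have full rectangular Lefschetz collections for every $a\ge1$. We do not treat the Freudenthal variety $E_7/P_7$, and we make no claim about the particular collection of [F1].

### Method

In [K1], Kuznetsov starts from a variety with two projective bundle structures. He links the two resulting decompositions of the derived category of a divisor by a chain of mutations, in which the canonical twist carries objects from one end to the other. Our proof resembles this in two respects.

First, we use a chain of mutations that depends on an angle $\theta$, so that one full turn is the anticanonical twist. A convexity argument then controls the whole chain, and no individual mutation has to be computed (§2). The models for this are Stokes filtrations, as used in [GGI, SS], and the Phragmén–Lindelöf indicator function.

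Second, for spinor varieties the input comes from the two projective bundle structures of $OG(n-1,2n)$. This is the type $D_n$ analogue [Kan] of the $G_2$ flag variety in [K1]. For Lagrangian Grassmannians we construct an orbifold with two weighted projective bundle structures. Passing from one structure to the other gives functors that satisfy Clifford relations (§4). This was suggested by the spin representation on cohomology [GM] and by categorical actions in type A such as [H].

**Conventions.** Functors are derived, and $\operatorname{Hom}^\bullet$ is the sum of all Ext groups. We write $\langle S\rangle$ for the thick subcategory generated by $S$, and $\mathcal C^\perp$ for the right orthogonal of $\mathcal C$. Members of exceptional collections are considered up to shift.

## 2. Rotating collections

**Definition 2.1.** A *rotating collection* on $X$ consists of:

- a finite set $\Sigma$, a permutation $\rho$ of $\Sigma$, and numbers $u_\sigma\in\mathbb C$ with $u_{\rho\sigma}=e^{2\pi i/m}u_\sigma$;
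- a locally finite subdivision of $\mathbb R$ into closed intervals, called *windows*, invariant under translation by $2\pi/m$;
- for each window $J$, objects $(E^J_\sigma)_{\sigma\in\Sigma}$ which in some order form a full exceptional collection.

Put $f_\sigma(\theta)=\operatorname{Re}(e^{-i\theta}u_\sigma)$. Let $J'=J'(\theta)$ be the window containing $\theta-\pi-\varepsilon$ for all small $\varepsilon>0$. We require:

**(R1)** $E^{J+2\pi/m}_{\rho\sigma}=E^J_\sigma(1)$.

**(R2)** If $\theta\in J$ and $\operatorname{Hom}^\bullet(E^J_\sigma,E^{J'}_\tau)\ne0$, then $\tau=\sigma$ or $f_\tau(\theta)<f_\sigma(\theta)$.

Fix a rotating collection. Call $\Lambda\subset\Sigma$ *$\theta$-lower* if $f_\sigma(\theta)\le f_\tau(\theta)$ for all $\sigma\in\Lambda$ and $\tau\notin\Lambda$.

**Lemma 2.2.** *If $\theta\in J$ and $\Lambda$ is $\theta$-lower, then*
$$\langle E^J_\sigma:\sigma\in\Lambda\rangle^\perp=\langle E^{J'}_\tau:\tau\notin\Lambda\rangle .$$
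*In particular, the admissible subcategory $\mathcal D_\theta(\Lambda)=\langle E^J_\sigma:\sigma\in\Lambda\rangle$ does not depend on the window $J\ni\theta$.*

*Proof.* Number $\Sigma=\{1,\dots,N\}$ so that $f_i(\theta)$ is nondecreasing and $\Lambda$ is an initial segment. The matrix $\chi(E^J_i,E^{J'}_j)$ is invertible, since both collections are full. It is triangular by (R2). Hence $\operatorname{Hom}^\bullet(E^J_i,E^{J'}_i)\neq0$.

Put $\mathcal C_i=\langle E_1^J,\dots,E_i^J\rangle$. These categories are generated by subcollections of an exceptional collection. So they are admissible, and
$$\mathcal C_{i-1}^\perp/\mathcal C_i^\perp\simeq\mathcal C_i/\mathcal C_{i-1}\simeq D^b(\mathbb C).$$
The object $E_i^{J'}$ lies in $\mathcal C_{i-1}^\perp$ but not in $\mathcal C_i^\perp$. Any nonzero object generates $D^b(\mathbb C)$, so $\mathcal C_{i-1}^\perp=\langle\mathcal C_i^\perp,E_i^{J'}\rangle$. Now use descending induction on $i$. ∎

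For $F\ne0$, let $\operatorname{supp}_JF\subset\Sigma$ index the nonzero components of $F$ with respect to the collection $E^J$. For $\theta\in J$ put
$$h_F(\theta)=\max_{\sigma\in\operatorname{supp}_JF}f_\sigma(\theta),$$
and let $\operatorname{top}_\theta F$ be the set of $\sigma\in\operatorname{supp}_JF$ attaining the maximum.

**Lemma 2.3.**

(a) *Neither $h_F(\theta)$ nor $\operatorname{top}_\theta F$ depends on $J$. For $t$ near $\theta$, the number $h_F(t)$ is the maximum of $f_\sigma(t)$ over $\sigma\in\operatorname{top}_\theta F$, and $\operatorname{top}_tF$ is the subset where it is attained.*

(b) *If $\Lambda$ is $\theta$-lower and $\operatorname{top}_\theta F_\sigma=\{\sigma\}$ for all $\sigma\in\Lambda$, then the $F_\sigma$ generate $\mathcal D_\theta(\Lambda)$.*

(c) *Suppose $\operatorname{top}_\theta F=\{\sigma\}$ and $\operatorname{top}_{\theta-\pi}G=\{\tau\}$, with $\sigma\ne\tau$ and $f_\sigma(\theta)\le f_\tau(\theta)$. Then $\operatorname{Hom}^\bullet(F,G)=0$.*

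*Proof.* (a) The set $\{\sigma:f_\sigma(\theta)<h_F(\theta)\}\cup\operatorname{top}_\theta F$ is the smallest $\theta$-lower set $\Lambda$ with $F\in\mathcal D_\theta(\Lambda)$. By Lemma 2.2 it is independent of $J$. The rest follows from continuity of the $f_\sigma$ on each window containing $\theta$.

(b) In the notation of the previous proof, $F_i$ lies in $\mathcal C_i$ but not in $\mathcal C_{i-1}$. Hence $\mathcal C_i=\langle\mathcal C_{i-1},F_i\rangle$.

(c) Let $\sigma'\in\operatorname{supp}_JF$ and $\tau'\in\operatorname{supp}_{J'}G$. Each $f$ changes sign under a half turn, so at $\theta$ we have
$$f_{\sigma'}\le f_\sigma\le f_\tau\le f_{\tau'}.$$
Equality throughout forces $(\sigma',\tau')=(\sigma,\tau)$. Thus $\sigma'\ne\tau'$, and (R2) applies. ∎

Call $\theta$ *generic* if the map $u\mapsto\operatorname{Re}(e^{-i\theta}u)$ is injective on the set $\{0\}\cup\{u_\sigma\}$. The next statement is the main point of this section.

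**Proposition 2.4.** *Let $\theta$ be generic and $\sigma\in\Sigma$. There is an exceptional object $P_\sigma(\theta)$, unique up to shift, such that*
$$\operatorname{top}_tP_\sigma(\theta)=\{\sigma\}\quad\text{for all }t\in[\theta-\pi,\theta].$$

*Proof.* Number $\Sigma$ as in Lemma 2.2, with $\sigma=i$. The category $\mathcal C_i\cap\mathcal C_{i-1}^\perp$ is generated by an exceptional object $P$. By Lemma 2.2, every object with the required property lies in this category. This gives uniqueness.

The object $P$ lies neither in $\mathcal C_{i-1}$ nor in $\mathcal C_i^\perp$. Therefore
$$\max\operatorname{supp}_JP=i=\min\operatorname{supp}_{J'}P. \tag{2.1}$$
By genericity, the function $\delta=h_P-f_i$ vanishes near $\theta$ and near $\theta-\pi$.

By Lemma 2.3(a), $\delta$ is locally a maximum of finitely many solutions of $y''+y=0$. So $\delta$ is continuous and solves this equation on $(\theta-\pi,\theta)$ except at finitely many points $t_k$, where $\delta'$ has jumps $c_k>0$. Integrating from $\theta-\pi$ gives
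$$0=\delta(\theta)=\sum_kc_k\sin(\theta-t_k).$$
Every term is positive, so there are no jumps. Thus $h_P=f_i$ on a neighbourhood of $[\theta-\pi,\theta]$.

Let $t\in[\theta-\pi,\theta]$ and $\tau\in\operatorname{top}_tP$. Then $f_\tau\le f_i$ near $t$, with equality at $t$. This forces $u_\tau=u_i$. By Lemma 2.3(a), $\operatorname{top}_tP$ is therefore locally constant, and hence constant, on the interval. By (2.1) it equals $\{i\}$. ∎

For each generic $\theta$, the $P_\sigma(\theta)$ form a full exceptional collection. As $\theta$ varies, these collections form the chain of mutations mentioned in the introduction. By (R1) and uniqueness,
$$P_\sigma(\theta)(1)=P_{\rho\sigma}(\theta+2\pi/m).\tag{2.2}$$

Call $\varphi\in\operatorname{Aut}(X)$ a *symmetry* if there is a permutation $\varphi$ of $\Sigma$ preserving $u$ such that $\operatorname{top}_\theta(\varphi^*E^J_\sigma)=\{\varphi\sigma\}$ whenever $\theta\in J$. In that case Lemma 2.3(b) gives $\varphi^*\mathcal D_\theta(\Lambda)=\mathcal D_\theta(\varphi\Lambda)$. Hence
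$$\varphi^*P_\sigma(\theta)=P_{\varphi\sigma}(\theta).\tag{2.3}$$

**Theorem 2.5.** *Suppose $X$ has a rotating collection. Then there are $\mathcal A$ and $R_\sigma$ satisfying parts 1 and 2 of Theorem A, with $(\Sigma,u)$ in place of $(QS(X),\kappa)$. Part 3 holds if $m\ge2$. Every symmetry permutes the objects of $\mathcal A$ and permutes the $R_\sigma$.*

*Proof.* Call $(\sigma,\alpha)$ an *exit pair* if $f_\sigma<0$ on $(\alpha-\pi,\alpha)$. For $u_\sigma\neq0$, such an $\alpha$ exists and is unique modulo $2\pi$. The construction of $P_\sigma(\alpha+\varepsilon)$ is independent of small $\varepsilon>0$. Call this object $A_{\sigma,\alpha}$. It has top $\{\sigma\}$ throughout $(\alpha-\pi,\alpha)$.

Fix a generic $\theta$. Define
$$\mathcal A=\{A_{\sigma,\alpha}:\theta<\alpha<\theta+2\pi/m\},\qquad R_\sigma=P_\sigma(\theta)\quad\text{for }u_\sigma=0.$$
By (2.2), the blocks $\mathcal A,\dots,\mathcal A(m-1)$ consist of the $A_{\sigma,\alpha}$ with $\theta<\alpha<\theta+2\pi$. There is one such object for each $\sigma$ with $u_\sigma\ne0$.

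*Orthogonality.* If $0<\alpha-\beta<2\pi$, choose $t\in(\alpha-\pi,\alpha)\cap(\beta,\beta+\pi)$. For exit pairs $(\sigma,\alpha)$ and $(\tau,\beta)$ we get $f_\sigma(t)<0<f_\tau(t)$. Lemma 2.3(c) gives $\operatorname{Hom}^\bullet(A_{\sigma,\alpha},A_{\tau,\beta})=0$. Objects with the same $\alpha$ belong to one exceptional collection $P(\alpha+\varepsilon)$.

For $\theta<\alpha<\theta+2\pi$, choose $t\in(\alpha-\pi,\alpha)\cap[\theta,\theta+\pi]$. The same lemma gives $\operatorname{Hom}^\bullet(A_{\sigma,\alpha},R_\tau)=0$. Applied at $\theta$, it also gives $\operatorname{Hom}^\bullet(R_\sigma,R_\tau)=0$ for all $\sigma\ne\tau$.

*Fullness.* Let $\Lambda=\{\sigma:f_\sigma(\theta)\le0\}$. By Lemma 2.3(b), the $R_\sigma$ and the $A_{\sigma,\alpha}$ with $\theta<\alpha<\theta+\pi$ generate $\mathcal D_\theta(\Lambda)$. Those with $\theta+\pi<\alpha<\theta+2\pi$ generate $\mathcal D_{\theta+\pi}(\Sigma\setminus\Lambda)$. By Lemma 2.2, the first category is the right orthogonal of the second. So together they generate $D^b(X)$.

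*Polarization.* Let $m\geq2$. By (2.2), $\operatorname{top}_\theta R_\sigma(1)=\{\rho\sigma\}$. Every nonzero $F\in\langle\mathcal A\rangle$ has $h_F(\theta)<0$. Hence $\mathbb L_{\mathcal A}(R_\sigma(1))$ also has top $\{\rho\sigma\}$ at $\theta$. It is an exceptional object of $\mathcal R$, because the induced polarization is an autoequivalence [KS1, Theorem 2.8]. By complete orthogonality it is a shift of some $R_\tau$, and its top shows that $\tau=\rho\sigma$.

The last assertion follows from (2.3). ∎

## 3. Grassmannians and quadrics

In this section put $t=m\theta/2\pi$ and $\zeta=e^{2\pi i/m}$.

### Grassmannians

Let $X=Gr(k,m)$, with tautological subbundle $U$. Let $\Sigma$ be the set of $k$-element subsets $I\subset\mathbb Z/m$, and put
$$\rho I=I+1,\qquad u_I=\sum_{a\in I}\zeta^a.$$
The windows are $c-1\le t\le c$ for $c\in\mathbb Z$. Lift $I$ to integers $i_1>\dots>i_k$ in $[c,c+m-1]$, and set
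$$E^c_I=\mathbb S^\lambda U^\vee,\qquad\lambda_a=i_a-k+a,$$
where $\mathbb S^\lambda$ is the Schur functor. This is Kapranov's full exceptional collection [Ka] twisted by $\mathcal O(c)$, and (R1) is clear.

We check (R2). Let $\mathbb S^\mu U^\vee$ be a member of the collection for $J'$. It corresponds to integers $j_1>\dots>j_k$ in $[t-m/2,t+m/2]$. The $i_a$ lie in $[t,t+m]$.

Suppose $\operatorname{Hom}^\bullet(\mathbb S^\lambda U^\vee,\mathbb S^\mu U^\vee)\ne0$. Then $\mathbb S^\mu\subset\mathbb S^\lambda\otimes\mathbb S^\gamma$ for some $\gamma$ with $H^\bullet(\mathbb S^\gamma U^\vee)\ne0$. By Bott's theorem, no number $\gamma_b+k-b$ lies in $[k-m,-1]$. Let $p$ of these numbers be nonnegative. Then
$$\gamma_p\ge p-k\quad(\text{if }p>0),\qquad\gamma_{p+1}\le p-m\quad(\text{if }p<k).$$
The Weyl inequalities for tensor products say that $\mu_{a+b-1}\le\lambda_a+\gamma_b\le\mu_{a+b-k}$, whenever the indices make sense. They give
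$$j_{a+p-k}\ge i_a\quad(a>k-p),\qquad j_{a+p}+m\le i_a\quad(a\le k-p).$$

So the $i$'s are matched bijectively with the $j$'s, and each matched pair satisfies
$$t\le i\le j\le t+m/2\qquad\text{or}\qquad t+m/2\le j+m\le i\le t+m.$$
In both cases $\cos\frac{2\pi(j-t)}m\le\cos\frac{2\pi(i-t)}m$, with equality only if $i\equiv j \pmod m$. Summing over the pairs proves (R2).

*The duality involution.* Let $m=2k$, and let $\iota$ be an automorphism with $\iota^*U=U^\perp$. We show that $\iota$ is a symmetry.

For $E_I^0=\mathbb S^\lambda U^\vee$, put $D_I=\mathbb S^{\lambda^T}U^\perp$. These bundles form the dual collection [Ka], so $\operatorname{Hom}^\bullet(E^0_{I'},D_I)\ne0$ exactly when $I'=I$. By Lemma 2.2, $\operatorname{top}_{\theta-\pi}D_I=\{I\}$ for all $\theta$ in window $0$.

The numbers $k-1+b-\lambda^T_b$ form the complement $\bar I$ of $I$ in $[0,2k-1]$. Hence $D_I=\iota^*E^{-k}_{\bar I-k}$. Also $u_{\bar I-k}=u_I$. This is the symmetry condition on window $-k$, and twisting gives it on all windows.

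### Quadrics

Let $X=Q^m$ with $m\ge3$. Let $S_\pm$ be the spinor bundles, with $S_+=S_-$ for odd $m$. We normalize them by the exact sequences
$$0\to S_\pm\to\mathcal O^{\oplus N}\to S_\mp(1)\to0.\tag{3.1}$$
Let $\Sigma$ consist of $\mathbb Z/m$, with $u_a=\zeta^a$, and of one or two spinor labels $\epsilon=\pm$, with $u_\epsilon=0$. Let $\rho a=a+1$ and $\rho\epsilon=-\epsilon$.

Subdivide $\mathbb R$ at $t\in\frac12\mathbb Z$. For $t$ interior to a window, take the line bundles $\mathcal O(a)$ with $t<a<t+m$. Add the bundles $E_\epsilon=S_{(-1)^j\epsilon}(j)$, where $j=\lceil t+m/2\rceil$. This is a full exceptional collection [Ka], and (R1) holds.

For two line bundles, (R2) is the case $k=1$ of the computation above. Let $j'$ be the spinor twist for $J'$, so that $j'-1\le t\le j'$.

- If $\operatorname{Hom}^\bullet(S_\pm(j),\mathcal O(b))\ne0$, then $b\ge j$ or $b<j-m$. For $\mathcal O(b)$ in the collection for $J'$, this forces $b=t\pm m/2$. So $f_b(\theta)=-1$.
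- If $\operatorname{Hom}^\bullet(\mathcal O(a),S_\pm(j'))\ne0$, then $a<j'$ or $a\ge j'+m$. This forces $a\in\{t,t+m\}$. So $f_a(\theta)=1$.
- We have $0\le j-j'\le m$. So (3.1) identifies $\operatorname{Hom}^\bullet(E^J_\epsilon,E^{J'}_{\epsilon'})$ with a shift of $\operatorname{Hom}^\bullet(E^{J'}_\epsilon,E^{J'}_{\epsilon'})$. This vanishes for $\epsilon\ne\epsilon'$.

Thus (R2) holds. For even $m$, a reflection exchanges $S_+$ and $S_-$, so it is a symmetry.

## 4. Clifford relations from two projective bundle structures

Let $V$ have dimension $2n$. We treat two cases together.

- **Case C:** $V$ is symplectic and $n\ge3$. Put $\nu=n+1$ and $d=n$.
- **Case D:** $V$ is orthogonal and $n\geq5$. Put $\nu=d=n-1$.

Let $Y$ be the variety of all $n$-dimensional isotropic subspaces $U\subset V$. It is $LG(n,2n)$ in case C, and two copies of $OG_+(n,2n)$ in case D. Its tangent bundle is $S^2U^\vee$, respectively $\Lambda^2U^\vee$. With $L=\det U^\vee$ we have $\omega_Y=L^{-\nu}$.

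Call $U$ and $U'$ *adjacent* if $\dim(U\cap U')=n-1$. In case C we also allow $U=U'$. All constructions below are equivariant for $Sp(V)$ or $Spin(V)$.

### The correspondence

In case D, let $H\subset Y\times Y$ be the variety of adjacent pairs. It is two copies of $OG(n-1,2n)$. Its projections $p,p'$ to $Y$ are $\mathbb P^{n-1}$-bundles. Put $\ell=U/(U\cap U')$.

In case C, let $0\to\mathcal O\to\mathcal T\to S^2U^\vee\to0$ be the bundle of tangent spaces to the Plücker cone, twisted by $L$. Thus $\mathcal T\subset\Lambda^nV\otimes L$. Define the stack
$$H=\big[\{(x,y)\in U^\vee\oplus\mathcal T:\ y\mapsto x^2,\ y\ne0\}/\mathbb G_m\big],$$
where $\mathbb G_m$ acts with weights $(1,2)$. The projection $p\colon H\to Y$ is a bundle of weighted projective stacks $\mathbb P(1^n,2)$. Let $\ell$ be its $\mathcal O(1)$.

The Plücker coordinates of the graph of a symmetric form are the minors of the form. Hence the points $[y]\in\mathbb P(\Lambda^nV)$ are exactly the subspaces $U'$ adjacent to $U$. They form a cone over the Veronese variety, with vertex $U$. Put $p'(x,y)=[y]$.

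The coarse space of $H$ is the variety of adjacent pairs. The stack $H$ is smooth, and it has nontrivial stabilizers only over the diagonal, which has codimension $n\geq 2$. So $H$ is the canonical smooth stack of its coarse space, and the exchange of $U$ and $U'$ lifts to it. Off the diagonal, $x$ identifies $\ell$ with $U/(U\cap U')$.

In both cases the form pairs $U/(U\cap U')$ with $U'/(U\cap U')$. So the exchange takes $\ell$ to $\ell^{-1}$; it suffices to check this off the diagonal. The definitions and the relative Euler sequence give
$$\ell^2=p'^*L\otimes p^*L^{-1},\qquad\omega_p=\ell^{-\nu-1}\otimes p^*L^{-1}.\tag{4.1}$$
The fibres $\mathbb P_U=p^{-1}(U)$ have dimension $d$. On each of them $\mathcal O,\dots,\mathcal O(\nu)$ is a full exceptional collection (Beilinson; see [AKO] for the weighted case).

### The functors

Put $w_jF=p_*(p'^*F\otimes\ell^j)$ for $F\in D^b(Y)$.

We need a square root $g$ of the twist by $L$. In case D, let $\mathcal D=D^b(Y)$ and let $g$ be the twist by the ample generator of the Picard group of each component. In case C, let $\mathcal D=D^b(Y)\oplus gD^b(Y)$ be the sum of two copies of $D^b(Y)$, with $g$ exchanging them and $g^2=-\otimes L$. Define endofunctors of $\mathcal D$ by
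$$v_a(g^kF)=g^{k-1}w_{k-a-1}F,\qquad F\in D^b(Y),\quad a,k\in\mathbb Z.$$
This is consistent by (4.1) and, in case D, because $\operatorname{Pic}H$ is torsion free. In both cases $\mathcal D$ has two summands, and each $v_a$ exchanges them. Write $\mathcal O=\mathcal O_Y$.

**Proposition 4.1.**

(a) *We have $gv_a\cong v_{a+1}g$ and $v_\nu\mathcal O\cong g\mathcal O[-d]$. The right adjoint of $v_a$ is $v_{a-\nu}[d]$.*

(b) *We have $v_a^2=0$, and $v_bv_a\cong v_av_b[-1]$ for $0<b-a<\nu$. For every $F$ there is an exact triangle*
$$v_av_{a+\nu}F[-1]\to v_{a+\nu}v_aF\to F[-d].$$

(c) *The common kernel of $v_0,\dots,v_{\nu-1}$ is generated by the structure sheaves of the components of $Y$.*

(d) *If $h<\nu$, then $\operatorname{Hom}^\bullet(g^\nu\mathcal O,v_{a_1}\cdots v_{a_h}\mathcal O)=0$ for all integers $a_1,\dots,a_h$.*

*Proof of (a).* The first formula is immediate from the definition. By (4.1), $w_{-\nu-1}\mathcal O=L[-d]$, which gives the second. By (4.1) and the exchange symmetry, the right adjoint of $w_j$ is $L^{-1}\otimes w_{j+\nu-1}[d]$. This gives the third.

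*Proof of (b).* Let $T=H\times_YH$ be the smooth proper stack of chains $(U,U',U'')$, with its two line bundles $\ell_1,\ell_2$. Let $\pi\colon T\to Y\times Y$ forget $U'$. The functor $w_iw_j$ has Fourier–Mukai kernel
$$\mathcal K_{i,j}=\pi_*(\ell_1^i\ell_2^j).$$
Call $e=i-j+1$ the *parameter* of this kernel.

After conjugating by $g$, it suffices to prove (b) on $D^b(Y)$. With $i=-a-2$ and $j=-b-1$ we have there
$$v_av_b=g^{-2}w_iw_j,\qquad v_bv_a=g^{-2}w_{j-1}w_{i+1}.\tag{4.2}$$
The two kernels have parameters $b-a$ and $a-b$. By (4.1), $\omega_T$ equals $\ell_1^{-\nu-3}\ell_2^{-\nu-1}$ up to a pullback from $Y\times Y$.

*Step 1: the open stratum.* Let $Z=\pi(T)$. Let $Z^\circ\subset Z$ be the locus where $M=U\cap U''$ has dimension $n-2$. Over $Z^\circ$, a chain is determined by the hyperplane $K=U\cap U'$ of $U$. This can be any hyperplane containing $M$, and $U'=K+(K^\perp\cap U'')$.

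So over $Z^\circ$ the map $\pi$ is the $\mathbb P^1$-bundle $\mathbb P(U/M)$, with $\ell_1=U/K$ and $\ell_2=K/M$. It follows that on $Z^\circ$
$$\mathcal K_{i,j}\cong S^{e-1}(U/M)\otimes\det(U/M)^j\cong\mathcal K_{j-1,i+1}[1]\quad(e>0),\tag{4.3}$$
and that $\mathcal K_{i,j}$ vanishes there for $e=0$.

We have $\dim Z=\dim Y+2d-1$. The complement of $Z^\circ$ is the diagonal $\Delta$ in case D, and the locus of adjacent pairs in case C. It has codimension at least $2$ in $Z$.

*Step 2: if $e\geq0$, then $\mathcal K_{i,j}$ is a sheaf.* Up to a pullback from $Y\times Y$, the square of $\ell_1^i\ell_2^j\otimes\omega_T^{-1}$ is $(\det U'^\vee)^{e+1}$. The coarse space of $T$ is finite over $Y^3$. So this bundle becomes ample after twisting by $\pi^*(L\boxtimes L)^N$ with $N\gg0$. Kodaira vanishing for smooth Deligne–Mumford stacks [MO] and Serre vanishing now give $R^q\pi_*(\ell_1^i\ell_2^j)=0$ for $q>0$.

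*Step 3: if $e\ge-\nu$ and $q\ge2$, then $\mathcal H^q(\mathcal K_{i,j})=0$, except that $\mathcal H^d(\mathcal K_{i,j})=\Delta_*L$ when $e=-\nu$.*

Off $\Delta$, the fibres of $\pi$ are curves. Indeed, if $U\ne U''$ are adjacent, every $U'$ adjacent to both contains $U\cap U''$. So these cohomology sheaves are supported on $\Delta$.

By homogeneity we may fix $U$ and apply the theorem on formal functions at $U''=U$. The reduced fibre is the image of the map $s\colon\mathbb P_U\to T$ sending $U'$ to $(U,U',U)$. This map is finite. It is an embedding except at the single point $U'=U$ in case C. We have $s^*(\ell_1^i\ell_2^j)=\mathcal O(e-1)$.

Away from that point, the normal space of $s$ in the stack of chains starting at $U$ is the tangent space of $\mathbb P_{U'}$ at $U$. This is the space of forms in $T_UY$ whose restriction to $K=U\cap U'$ vanishes. So the conormal bundle is
$$N^\vee=U\otimes\mathcal O(1)\ \text{ in case C},\qquad N^\vee=K\otimes\mathcal O(1)\ \text{ in case D}.$$
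Changing a coherent sheaf at one point does not change its cohomology in degrees $q\ge2$. In these degrees, the graded pieces of the formal neighbourhood therefore contribute
$$H^q(\mathbb P_U,S^kN^\vee\otimes\mathcal O(e-1)),\qquad k\ge0.$$

In case C this bundle is a sum of copies of $\mathcal O(k+e-1)$. In case D, for $k\geq1$, it is the kernel of the surjection
$$S^kU\otimes\mathcal O(k+e-1)\to S^{k-1}U\otimes\mathcal O(k+e).$$
Line bundles of degree at least $-\nu$ have no higher cohomology. So the only nonzero contribution is $H^d(\mathcal O(-\nu-1))=\mathbb C$, for $k=0$ and $e=-\nu$. As $U$ varies, it gives the line bundle $R^dp_*\ell^{-\nu-1}=L$ on $\Delta$.

*Step 4: duality.* Let $c$ be the codimension of $Z$ in $Y\times Y$. Let $\mathcal K$ be a kernel with parameter $0\le e\le\nu$. It is a sheaf by Step 2. Grothendieck duality gives, up to a line bundle,
$$\mathcal Ext^{q}(\mathcal K,\omega_{Y\times Y})\cong\mathcal H^{q-c+1}(\mathcal K'),$$
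where $\mathcal K'$ is a kernel with parameter $-e$. Every kernel with parameter $-e$ arises in this way.

By Step 3, these sheaves vanish for $q>c$, except when $e=\nu$ and $q=c+d-1$. In that case the support $\Delta$ has codimension $c+2d-1\ge q+2$.

If $e=0$, the support of $\mathcal K$ has codimension greater than $c$. Then all the $\mathcal Ext$ sheaves vanish, and $\mathcal K=0$.

Let $e>0$. A sheaf with support of codimension $c$ satisfies Serre's condition $S_2$ on its support if $\operatorname{codim}\mathcal Ext^q\ge q+2$ for all $q>c$. Its dual $\mathcal Ext^c$ then does too [HL, Proposition 1.1.10]. Thus $\mathcal K$ and $\mathcal H^1(\mathcal K')$ are $S_2$ on $Z$, and $\mathcal H^0(\mathcal K')=0$.

Such sheaves are determined by their restrictions to $Z^\circ$. So (4.3) extends to an isomorphism $\mathcal K_{i,j}\cong\mathcal H^1(\mathcal K_{j-1,i+1})$. For $e<\nu$ we obtain $\mathcal K_{j-1,i+1}\cong\mathcal K_{i,j}[-1]$. For $e=\nu$ we obtain a triangle
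$$\mathcal K_{i,j}[-1]\to\mathcal K_{j-1,i+1}\to\Delta_*L[-d].$$
Together with (4.2), this proves (b).

*Proof of (c).* An object $F\in D^b(Y)$ lies in the common kernel exactly when
$$\operatorname{Hom}^\bullet(\mathcal O(j),p'^*F|_{\mathbb P_U})=0\quad\text{for }1\le j\le\nu\text{ and all }U.$$
This means that $p'^*F|_{\mathbb P_U}\in\langle\mathcal O\rangle$ for all $U$. Structure sheaves of components have this property.

Conversely, the property gives $p'^*F\cong p^*G$ with $G=p_*p'^*F$. By flatness, $p'^*\mathcal H^q(F)\cong p^*\mathcal H^q(G)$. Every line of $Y$ lies in some $p'(\mathbb P_U)$. So the fibre dimension of $\mathcal H^q(F)$ is constant along lines, and hence on each component. Thus $\mathcal H^q(F)$ is a vector bundle which is trivial on every line. Such a bundle is trivial on each component [AW, Proposition 1.2].

In case C we must also consider objects $gF$. For these the condition reads $p'^*F|_{\mathbb P_U}\in\langle\mathcal O(-1)\rangle$. At the stacky point, $\mu_2$ acts trivially on $p'^*F$ and nontrivially on $\mathcal O(-1)$. So the derived fibre of $F$ at every $U$ vanishes, and $F=0$.

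*Proof of (d).* In case C we may assume that $\nu+h$ is even, since otherwise the two objects lie in different summands. Put $r=-(\nu+h)/2$. The group in question is the cohomology of a line bundle
$$(\det U_0^\vee)^r\otimes\ell_1^{j_1}\otimes\cdots\otimes\ell_h^{j_h}$$
on the smooth stack $H_h$ of chains $(U_0,\dots,U_h)$.

Let $\widetilde H_h$ parametrize an isotropic subspace $M$ of dimension $n-h$ together with a chain of the same length in $M^\perp/M$. (The definition of $H$ makes sense in every positive rank, and it is compatible with passing to $M^\perp/M$.) The stack $\widetilde H_h$ is smooth, being an iterated weighted projective bundle over the variety of pairs $M\subset U_0$.

The intersection of the members of a chain has dimension at least $n-h$, with equality for a general chain. So $\widetilde H_h\to H_h$ is proper and birational, and we may compute the cohomology on $\widetilde H_h$.

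Push forward to the isotropic Grassmannian of subspaces $M$. The bundles $\ell_i$ come from the chain in $M^\perp/M$, and $\det U_0^\vee=\det M^\vee\otimes\det(U_0/M)^\vee$. Hence the cohomology sheaves of the pushforward are homogeneous bundles whose irreducible factors have highest weights $(r,\dots,r;\mu)$, with $r$ repeated $n-h$ times.

Add the half-sum of positive roots, which is $(n,\dots,1)$ in case C and $(n-1,\dots,0)$ in case D. The first $n-h$ coordinates become
$$\tfrac{n-h-1}2,\ \tfrac{n-h-3}2,\ \dots,\ -\tfrac{n-h-1}2.$$
In case C the number $n-h$ is odd, so one coordinate is zero. In case D we have $n-h\ge2$, so two coordinates sum to zero. The weight is singular in both cases, and Bott's theorem gives the vanishing. ∎

## 5. Lagrangian Grassmannians and spinor varieties

Let $S$ be a set of integers of diameter less than $\nu$. Put $v_S=\prod_{a\in S}v_a$. By Proposition 4.1(b), this is independent of the order up to shift.

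**Proposition 5.1.** *The objects $v_{S+\nu}\mathcal O_{Y_0}$, where $S\subset\{0,\dots,\nu-1\}$ and $Y_0$ is a component of $Y$, form a full exceptional collection of $\mathcal D$ in a suitable order.*

*Proof.* Let $\mathcal N_j=\bigcap_{j\le a<\nu}\ker v_a$. Then $\mathcal N_\nu=\mathcal D$, and $\mathcal N_0$ is given by Proposition 4.1(c). For $j<a<\nu$, the functor $v_a$ commutes up to shift with $v_j$ and with $v_{j+\nu}$. So $v_{j+\nu}$ preserves $\mathcal N_{j+1}$, and $v_j$ maps $\mathcal N_{j+1}$ into $\mathcal N_j$.

The triangle in Proposition 4.1(b) now shows that $\mathcal N_{j+1}$ is generated by $\mathcal N_j$ and $v_{j+\nu}\mathcal N_j$. For $F,G\in\mathcal N_j$, adjunction and the same triangle give
$$\operatorname{Hom}^\bullet(v_{j+\nu}F,G)=0,$$
$$\operatorname{Hom}^\bullet(v_{j+\nu}F,v_{j+\nu}G)\cong\operatorname{Hom}^\bullet(F,v_jv_{j+\nu}G[d])\cong\operatorname{Hom}^\bullet(F,G).$$
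So a full exceptional collection of $\mathcal N_j$, followed by its image under $v_{j+\nu}$, is a full exceptional collection of $\mathcal N_{j+1}$. ∎

Call $I\subset\mathbb Z/2\nu$ a *transversal* if it contains exactly one element of each pair $\{a,a+\nu\}$. Put $\xi=e^{\pi i/\nu}$ and $u_I=\sum_{a\in I}\xi^a$. Take the windows $[(c-1)\pi/\nu,\ c\pi/\nu]$ for $c\in\mathbb Z$, and define
$$E^c_I=v_{\{a\,:\ c+\nu\le a<c+2\nu,\ a\bmod2\nu\,\in I\}}\ g^c\mathcal O.$$
Then $gE^c_I=E^{c+1}_{I+1}$.

**Proposition 5.2.** *The objects $E_I^c$ satisfy (R2).*

*Proof.* Applying a power of $g$, we may assume that $-\pi/\nu<\theta\le0$. Then $J'$ is window $-\nu$. The window $J$ is either window $0$ or, if $\theta=0$, window $1$.

For transversals $I$ and $I'$ put
$$S=\{0\le a<\nu:a\notin I\},\qquad S'=\{0\le a<\nu:a\in I'\}.$$
Thus $I=I'$ exactly when $S$ and $S'$ are complementary. With $\Omega=g^{-\nu}\mathcal O$, we have $E^0_I=v_{S+\nu}\mathcal O$ and $E^{-\nu}_{I'}=v_{S'}\Omega$. By Proposition 4.1(a,d), $\operatorname{Hom}^\bullet(\mathcal O,W\Omega)=0$ for every word $W$ of length less than $\nu$ in the $v_a$. We ignore shifts below.

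*Window $0$.* Adjunction gives
$$\operatorname{Hom}^\bullet(E^0_I,E^{-\nu}_{I'})=\operatorname{Hom}^\bullet(\mathcal O,v_Sv_{S'}\Omega).\tag{5.1}$$
This vanishes if $S\cap S'\neq\emptyset$, since $v_a^2=0$. It also vanishes if $|S|+|S'|<\nu$. So it vanishes unless $I=I'$.

*Window $1$, with $\theta=0$.* Recall that $g\mathcal O=v_\nu\mathcal O$. If $0\in S$, then $E^1_I=E^0_I$ and we are done. Otherwise $E^1_I=v_{2\nu}v_{S+\nu}v_\nu\mathcal O$, and
$$\operatorname{Hom}^\bullet(E^1_I,E^{-\nu}_{I'})=\operatorname{Hom}^\bullet(\mathcal O,v_0v_Sv_\nu v_{S'}\Omega).$$
Suppose this is nonzero. Each $v_a$ with $a\in S$ commutes with all the other letters, so $S\cap S'=\emptyset$.

If $0\in S'$, apply the triangle of Proposition 4.1(b) to an object $v_0F$. It gives $v_0v_\nu v_0F\cong v_0F$. The group then reduces to (5.1), so $I=I'$.

If $0\notin S'$, put $B=\{0,\dots,\nu-1\}\setminus(S\cup S')$. Then $0\in B$. The word has length $\nu-|B|+2$, so $|B|\le2$. The transversal $I'$ is obtained from $I$ by replacing each $b\in B$ with $b+\nu$. Hence
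$$f_{I'}(0)-f_I(0)=-2\sum_{b\in B}\cos(\pi b/\nu)<0,$$
because $B=\{0\}$ or $B=\{0,b\}$ with $0<b<\nu$. ∎

We now obtain rotating collections in both cases.

For $X=OG_+(n,2n)$ we have $m=2\nu$. Let $\Sigma$ be the set of all transversals, with $\rho I=I+1$. Restrict the $E^c_I$ to the component $X$ of $Y$.

For $X=LG(n,2n)$ we have $m=\nu$. The parity of $c+|I\cap[c+\nu,c+2\nu)|$ does not depend on $c$, and it determines the summand of $\mathcal D$ containing $E^c_I$. Let $\Sigma$ be the set of transversals of even parity, with $\rho I=I+2$.

In each case (R1) follows from $gE_I^c=E_{I+1}^{c+1}$. Propositions 5.1 and 5.2 give the remaining conditions.

## 6. Proof of Theorem A

Up to isomorphism, each irreducible factor of $X$ is one of the varieties treated in §3 and §5. The omitted small-rank cases are projective spaces or quadrics, and $Q^2=\mathbb P^1\times\mathbb P^1$. Choose one model for each isomorphism class.

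**The spectra.** For each factor, $QS$ is reduced. It is identified with $\Sigma$ compatibly with $\rho$, and $\kappa$ is a nonzero constant multiple of $u$. This follows from the known presentations.

- For $Gr(k,m)$, the points of $QS$ are the $k$-element sets $\{x_j\}$ of roots of $x^m=(-1)^{k+1}$. The group $\mu_m$ acts by scaling, and $\kappa=m\sum x_j$ [R].
- For $Q^m$, there are $m$ points where the hyperplane class satisfies $h^m=4$. There are also one or two points with $h=0$, according as $m$ is odd or even [B]. For even $m$, the primitive class of degree $m/2$ takes opposite nonzero values at these two points. So $\rho$ exchanges them.
- For $OG_+(n,2n)$, write the special Schubert classes as $\frac12e_i(x_1,\dots,x_\nu)$. For $LG(n,2n)$, write them as $e_i(x_1,\dots,x_\nu)$. At $q=1$, the presentations of Kresch and Tamvakis [KT1, KT2] become
$$e_i(x_1^2,\dots,x_\nu^2)=0\quad(0<i<\nu),$$
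together with $e_\nu(x)^2=4$ for $OG_+$, and $e_\nu(x)=\frac12$ for $LG$. Hence $\{x_j\}=\{x_0\xi^a:a\in I\}$ for a fixed $x_0\neq0$ and a transversal $I$. For $LG$ the last equation fixes the parity of $I$. Replacing $x_0$ by $\xi x_0$ if necessary, we may take it to be even. The number of points equals the rank of the cohomology, so $QS$ is reduced. The group $\mu_m$ acts by scaling, and $\kappa$ is proportional to $\sum x_j$.

Multiplying $u$ by $z\in\mathbb C^\times$ and translating the windows by $\arg z$ preserves the axioms. So we may assume that $u=\kappa$ on each factor.

**Products.** Let $X=\prod X_i$, where $X_i$ has index $m_i$. Then $m=\gcd(m_i)$ and $\mathcal O(1)=\boxtimes_i\,\mathcal O(m_i/m)$. Put
$$\Sigma=\prod_i\Sigma_i,\qquad u=\sum_iu_i,\qquad\rho=\prod_i\rho_i^{m_i/m}.$$
Use the common refinement of the windows and the external products of the collections. Axiom (R1) is clear, and (R2) follows from the Künneth formula. By the quantum Künneth formula, $(\Sigma,u,\rho)=(QS(X),\kappa,\rho)$.

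Theorem 2.5 now gives parts 1 and 2, and part 3 when $m\ge2$. If $m=1$, then $\rho$ is the identity, and the induced polarization is a shift of the inverse Serre functor of $\mathcal R$ [KS1, Theorem 2.8]. So part 3 follows from part 2.

**Automorphisms.** Exceptional objects are rigid, so the identity component of $\operatorname{Aut}(X)$ fixes them. The component group is generated by permutations of isomorphic factors, the duality involutions of factors $Gr(k,2k)$, and the reflections of even-dimensional quadrics.

Permutations of factors are clearly symmetries. The other generators are symmetries of the factors by §3. They remain symmetries of $X$, because the top of an external product is the product of the tops. Theorem 2.5 gives part 4. ∎

Finally, suppose $\nu$ is a power of $2$. Then $1,\xi,\dots,\xi^{\nu-1}$ are linearly independent over $\mathbb Q$, so no $u_I$ vanishes and $\mathcal R=0$. This gives the rectangular collections announced in the introduction.
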